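\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[a4paper,margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Hypothesis}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\def\R{\mathbb R}
\def\p{\mathbb P}
\def\H{\mathcal H}
\def\Q{\mathcal Q}
\def\B{\mathcal B}
\def\Y{\mathcal Y}
\def\D{\mathcal D}
\def\d{\,\mathrm d}
\def\OPS{\mathrm{OP}\mathcal S}
\def\bT{\bar\Theta}
\def\eps{\varepsilon}

\begin{document}

\title{\textbf{Universal cusp formation in the C\'ordoba--C\'ordoba--Fontelos equation and its persistence under pseudo-differential noise}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the singularity formed by a large class of smooth solutions of the C\'ordoba--C\'ordoba--Fontelos equation. Every smooth positive superposition of centred Poisson kernels, whatever its size, blows up in finite time and converges after rescaling to one and the same self-similar profile. At the blow-up time the solution has a cusp $|x|^\alpha$ with a universal exponent $\frac12<\alpha<\frac23$. The same holds on an open set of even data. The proof rests on a contraction of the rescaled flow in a Wasserstein-type distance and uses no numerical computation. We then add Stratonovich noise whose amplitude is any reflection-invariant, nearly skew-adjoint pseudo-differential operator of order at most one. Blow-up with the same profile and rate occurs with positive probability at every noise intensity, and with probability exponentially close to one for weak noise or large data.
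\end{abstract}

\tableofcontents

\section{Introduction}

We study singularity formation in the equation
\begin{equation}\label{ccf}
\partial_tv+(\H v)\partial_xv=0,\qquad \H f(x)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{f(y)}{y-x}\d y,\qquad t>0,\ x\in\R .
\end{equation}
C\'ordoba, C\'ordoba and Fontelos \cite{CCF} proposed it as a one-dimensional analogue of the surface quasi-geostrophic and Birkhoff--Rott equations. We call it the CCF equation.

\subsection{Motivation: which singularity does a smooth solution form?}

Several proofs of blow-up for \eqref{ccf} are known \cite{CCF,SV}. They argue by contradiction and give no information on the shape of the singularity. Silvestre and Vicol \cite{SV} conjectured that maxima generically turn into square-root cusps. Hoang and Radosz \cite{HR} singled out cusp formation from even data as a central problem, and obtained a cusp-or-needle alternative for a simplified equation. Computations \cite{EF,LSS,W} point to self-similar collapse at the scale $(T-t)^{1+\lambda}$ with $\lambda\approx1.18$, which corresponds to a cusp exponent close to $0.54$. They also reveal unstable profiles with smaller values of $\lambda$.

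The derivative of a solution of \eqref{ccf} solves the generalised Constantin--Lax--Majda equation with parameter $a=-1$. For that family, stable self-similar blow-up near $a=0$ was proved in \cite{EGM,CHH}. Huang, Qin, Wang and Wei \cite{HQWW} constructed exact profiles for all $a\le1$ by Schauder's theorem; for $a=-1$ they obtain $0<\lambda<2$. Recently, Huang and Li \cite{HL} derived asymptotically self-similar solutions from these profiles, by finite-codimensional stability and a shooting argument. These results construct special solutions close to a profile. They leave open the following question.

\begin{quote}
\textbf{Universality question:} \emph{Do prescribed smooth data, far from any profile, develop a self-similar cusp, and is this cusp independent of the data?}
\end{quote}

We answer it affirmatively for an explicit infinite-dimensional cone of data, which contains $(1+x^2)^{-1}$, and for a neighbourhood of that cone among even functions.

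\subsection{Stratonovich pseudo-differential noise}

Alonso-Or\'an, Granero-Belinch\'on, Miao and Tang \cite{AGMT} developed a local theory for
\begin{equation}\label{sccf}
\mathrm dv+(\H v)\partial_xv\d t=\eps\,\Q v\circ\mathrm dW(t),\qquad v(0)=v_0,
\end{equation}
where $W$ is a real Brownian motion and $\Q$ is a pseudo-differential operator. They asked which features of the deterministic singularity survive the noise. For transport noise $\Q=\sigma(x)\partial_x$ they proved blow-up with high probability from steep data; linear It\^o noise had been treated in \cite{AMT}.

Two issues remain open in \cite{AGMT}. First, the argument follows a maximum along a stochastic flow, so it does not apply to nonlocal $\Q$. Second, the blow-up rate obtained there is conditional. It assumes that $\Lambda v$ diverges at the transported maximum, and it involves the limit of a random energy ratio, which is assumed to exist. We resolve both issues for the data above and for every admissible $\Q$ that commutes with the reflection $x\mapsto-x$.

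\subsection{A contraction behind the singularity formation}

The proof has three ingredients.

Positive superpositions of Poisson kernels form an invariant cone, because the backward flow is a complete Bernstein function of $x^2$. This is consistent with the computations in \cite{LSS}, where the complex singularities lie on the imaginary axis.

After rescaling, we compare two solutions in the cone through the positions $y$ of their level sets, measured in the coordinate $y^{-3/2}$. In the resulting $L^2$ distance the nonlocal interaction cancels exactly, and the flow is a strict contraction. The cancellation is a form of the identity for $\int h\,\H h\,y^{-1}\d y$ that is used in linear stability analysis, for instance in \cite{CHH}. A Wasserstein contraction for a different one-dimensional model, which is a gradient flow, appears in \cite{CFP}.

Finally, reflection symmetry forces the principal symbol of $\Q$ to vanish at the origin. The noise is therefore subcritical at the singular point, and a Lyapunov function traps the solution near the profile without any use of characteristics. Self-similar blow-up under additive noise was obtained for wave maps in \cite{GHL}.

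\section{Notation, background and main results}

\subsection{Function spaces and related notation}

Write $\Lambda=-\H\partial_x$, $\D=(1-\partial_x^2)^{1/2}$, $\langle y\rangle=(1+y^2)^{1/2}$ and $H^\infty=\bigcap_sH^s$. Positive constants $c,C$ may change from line to line.

Let $X$ be the completion of $\{\phi-\phi(0):\phi\in H^\infty\text{ even}\}$ in the Hilbert norm
\[
\|f\|_X^2=\|f\|_{\dot H^{5/4}}^2+\|f\|_{\dot H^5}^2 .
\]
For $f\in X$, the function $\H f$ is the odd primitive of $\H f'$. By Sobolev embedding, both $F=f$ and $F=\H f$ satisfy
\begin{equation}\label{X}
[F]_{C^{3/4}}+\|F'\|_{W^{3,4}}+\|F'\|_{W^{3,\infty}}+\|F''\|_{H^3}\lesssim\|f\|_X,\qquad F(0)=0 .
\end{equation}
We use the two bounded functionals
\[
M[f]=(\H f)'(0)=\frac1\pi\int_\R\frac{f(y)}{y^2}\d y,\qquad \nu[f]=\tfrac12f''(0).
\]

\subsection{Structure of the noise amplitude and of the data}

Let $\OPS^m$ denote the operators with symbols in H\"ormander's class $S^m_{1,0}$, with bounds uniform in $x$.

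\begin{Hypothesis}\label{hyp}
The operator $\Q\in\OPS^1$ preserves real functions, commutes with the reflection $x\mapsto-x$, and satisfies $\Q+\Q^*\in\OPS^0$.
\end{Hypothesis}

This covers every reflection-invariant amplitude admitted in \cite{AGMT}, since a reflection-invariant multiplier of the class $\mathbb B^\beta$ there is self-adjoint and hence of order zero. Examples are $\Q=\sigma(x)\partial_x\D^{\beta-1}$ with $\sigma$ an odd Schwartz function and $0\le\beta\le1$.

By \cite[Theorem 2.1]{AGMT}, for $v_0\in H^s$ with $s>7/2$, problem \eqref{sccf} has a unique maximal solution $v\in C([0,T^*);H^s)$. The lifespan $T^*$ does not depend on $s$, and
\begin{equation}\label{crit}
\limsup_{t\uparrow T^*}\big(\|\partial_xv\|_{L^\infty}+\|\Lambda v\|_{L^\infty}\big)=\infty\quad\text{a.s. on }\{T^*<\infty\}.
\end{equation}
By uniqueness, even data give even solutions.

\begin{Definition}
A \emph{Poisson mixture} is a function $v_0\in H^\infty$ of the form
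\[
v_0(x)=\int_0^\infty\frac{a^2}{a^2+x^2}\d m(a),
\]
where $m$ is a nonzero finite positive measure on $(0,\infty)$.
\end{Definition}

Any compactly supported $m$ is allowed. The functions $(1+x^2)^{-\beta}$ with $\frac14<\beta\le1$ are further examples.

\subsection{Statement of the main results}

Given $\lambda>0$ and $\bT\in X$, we say that a solution \emph{blows up with profile $\bT$} if $T^*<\infty$ and, for some $b>0$,
\begin{equation}\label{ss}
\frac{v(t,0)-v\big(t,\,b(T^*-t)^{1+\lambda}\,\cdot\,\big)}{\frac\lambda2\,b\,(T^*-t)^\lambda}\longrightarrow\bT\quad\text{in }X\quad\text{as }t\uparrow T^*.
\end{equation}

\begin{Theorem}[Universality of the singularity]\label{T1}
There exist $\lambda\in(1,2)$ and a smooth function $\bT\in X$ with the following properties.
\begin{enumerate}[label={\rm(\roman*)}]
\item The function $-\frac\lambda2(-t)^\lambda\,\bT\big(x/(-t)^{1+\lambda}\big)$ solves \eqref{ccf} for $t<0$. Moreover, $\bT(y)\sim c_*|y|^\alpha$ as $|y|\to\infty$, where $c_*>0$ and $\alpha=\frac\lambda{1+\lambda}\in(\frac12,\frac23)$.
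\item For every Poisson mixture $v_0$, the solution of \eqref{ccf} blows up with profile $\bT$.
\item The set $\mathcal U$ of even $v_0\in H^9$ for which the solution of \eqref{ccf} blows up with profile $\bT$ is open among the even functions of $H^9$.
\end{enumerate}
\end{Theorem}

In particular, $\mathcal U$ contains smooth compactly supported functions. The index $9$ is not optimised.

\begin{Theorem}[Persistence under pseudo-differential noise]\label{T2}
Let Assumption \ref{hyp} hold and let $v_0\in\mathcal U$. Denote by $\Omega_*$ the event that the solution of \eqref{sccf} blows up with profile $\bT$. Then
\[
\p(\Omega_*)>0\quad\text{and}\quad\p(\Omega_*)\ge1-Ce^{-c/\eps^2}\qquad\text{for every }\eps>0 .
\]
For $\eps=1$ and the datum $Nv_0$ with $N\ge1$, one has $\p(\Omega_*\cap\{T^*\le C/N\})\ge1-Ce^{-cN}$. The constants depend only on $v_0$ and $\Q$.
\end{Theorem}

\begin{Theorem}[Blow-up rate and cusp]\label{T3}
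Whenever \eqref{ss} holds,
\begin{equation}\label{rate}
\lim_{t\uparrow T^*}(T^*-t)\,\Lambda v(t,0)=\lim_{t\uparrow T^*}(T^*-t)\|\Lambda v(t)\|_{L^\infty}=1+\frac\lambda2 .
\end{equation}
Suppose in addition that $\eps=0$, or that $\Q=\sigma\partial_x$ with $\sigma$ an odd Schwartz function. Then $v(t)$ stays bounded in $C^\alpha$ and converges locally uniformly to a function $v(T^*)$, and
\[
v(T^*,0)-v(T^*,x)\sim\tfrac\lambda2\,c_*\,b^{1-\alpha}|x|^\alpha\qquad\text{as }x\to0 .
\]
\end{Theorem}

\begin{Remark}[Scope of the results]\
\begin{enumerate}[label={\bf(\arabic*)}]
\item \textbf{The cusp is not a square root.} On the open set $\mathcal U$, the exponent at the first singular time is strictly larger than $\frac12$. We expect $\bT$ to be the profile of \cite{HQWW} and the one computed in \cite{EF,W}. We neither use nor prove this identification.
\item \textbf{The rate is deterministic.} Take a Poisson mixture and odd transport noise, so that the transported maximum is the origin. On $\Omega_*$ the divergence assumed in \cite[Theorem 2.3]{AGMT} does occur, and the coefficient that appears there as a random variable equals $1+\lambda/2$. In \eqref{ss}, the noise affects only $T^*$, the scale $b$ and the height $v(t,0)$.
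\item \textbf{What is not proved.} We make no claim about non-even data or about noise that breaks the symmetry. For non-even $h$, the integral in \eqref{cancel} below equals $\frac\pi2(\H h(0))^2$, which has the unfavourable sign. Some restriction on even data is also to be expected, in view of the other scenarios found numerically in \cite{W,HTW}.
\end{enumerate}
\end{Remark}

\subsection{Plan of the paper}

Section \ref{S3} introduces the rescaling, the invariant cone and two facts about $\Q$. Section \ref{S4} proves the contraction, constructs $\bT$, and shows that all Poisson mixtures converge to it. Section \ref{S5} traps solutions of \eqref{sccf} near $\bT$ and completes the proofs of the three theorems.

\section{Preliminaries}\label{S3}

For $A,\ell>0$ put $Sv(y)=A^{-1}\big(v(0)-v(\ell y)\big)$. Given an even solution $v$ and values $A_1,\ell_1>0$ at a time $t_1$, define $A$, $\ell$ and $\tau$ by
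\begin{equation}\label{mod}
\frac{\mathrm d}{\mathrm dt}\frac1\ell=\frac{\Lambda v(t,0)}\ell-\frac12\partial_x^2v(t,0),\qquad
\frac{\mathrm d}{\mathrm dt}\frac1A=\frac2\ell,\qquad
\frac{\mathrm d\tau}{\mathrm dt}=\frac A\ell,\quad\tau(t_1)=0,
\end{equation}
for as long as $1/\ell>0$. These processes are adapted and $C^1$ in time. With $\Theta=Sv$ we have
\[
A_\tau=-2A,\qquad\ell_\tau=-\kappa\ell,\qquad\kappa=M[\Theta]+\nu[\Theta].
\]
If $\eps=0$, then
\begin{equation}\label{resc}
\Theta_\tau+(\kappa y-\H\Theta)\Theta_y=2\Theta .
\end{equation}
In that case $\nu=\nu[\Theta]$ solves $\nu_\tau=2\nu(1-\nu)$, so the normalisation $\nu=1$ is preserved.

\begin{Lemma}\label{cont}
Suppose that $\kappa\ge3$, and that $\kappa$, $\|\Theta_y\|_{L^\infty}$ and $\|\H\Theta_y\|_{L^\infty}$ are bounded on $[t_1,T^*)$. Then $T^*\le t_1+\ell_1/A_1$, and $\tau\to\infty$ as $t\uparrow T^*$.
\end{Lemma}
\begin{proof}
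We have $\mathrm dt/\mathrm d\tau=\ell/A\le e^{-\tau}\ell_1/A_1$, which bounds $T^*$. If $\tau$ stayed bounded, so would $A/\ell$, and this would contradict \eqref{crit}.
\end{proof}

A complete Bernstein function is a function on $(0,\infty)$ of the form
\[
r\mapsto c_0+c_1r+\int_0^\infty\frac r{r+\beta}\d\varpi(\beta),\qquad c_0,c_1\ge0,\quad\varpi\ge0 .
\]
The representation is unique. These functions form a convex cone that is closed under composition and under pointwise limits. The reciprocal of a nonzero one is a Stieltjes function, that is, a complete Bernstein function divided by $r$. See \cite[Chapters 6--7]{SSV}.

\begin{Lemma}[Invariant cone]\label{cone}
If $v_0$ is a Poisson mixture, then so is the solution $v(t)$ of \eqref{ccf} for every $t<T^*$.
\end{Lemma}
\begin{proof}
A nonzero even $v\in H^\infty$ is a Poisson mixture if and only if $r\mapsto v(0)-v(\sqrt r)$ is a complete Bernstein function. Consider the standard iteration
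\[
v^0=v_0,\qquad\partial_tv^{n+1}+(\H v^n)\partial_xv^{n+1}=0,\qquad v^{n+1}(0)=v_0 .
\]
On a time interval that depends only on $\|v_0\|_{H^2}$, the iterates are even, continuous with values in $H^\infty$, and bounded in $H^2$. They converge to $v$ in $L^2$, and hence uniformly.

Suppose that $v^n(t)$ is a mixture with measure $m_t$ for each $t$. Since $\H\frac{a^2}{a^2+x^2}=-\frac{ax}{a^2+x^2}$, the characteristics in the variable $r=x^2$ solve
\[
\dot r=-\Psi_t(r),\qquad\Psi_t(r)=\int\frac{2ar}{a^2+r}\d m_t(a).
\]
The field $\Psi_t$ is continuous in $(t,r)$ and Lipschitz in $r$, with constant $2\Lambda v^n(t,0)$. By Euler's scheme, the backward flow is a pointwise limit of compositions of maps $r\mapsto r+h\Psi_{t_j}(r)$ with $h>0$. It is therefore a complete Bernstein function. Its composition with $v_0(0)-v_0(\sqrt r)$ is $v^{n+1}(t,0)-v^{n+1}(t,\sqrt r)$, so $v^{n+1}(t)$ is a mixture. Let $n\to\infty$, and repeat the argument on consecutive time intervals.
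\end{proof}

For a functional $F$ we write $\nabla_\Q F(v)=DF(v)[\Q v]$. In It\^o's formula, the noise in \eqref{sccf} contributes
\[
\eps\nabla_\Q F\d W+\tfrac12\eps^2\nabla_\Q^2F\d t .
\]
Part (i) of the next lemma is the cancellation mechanism of Tang and Wang \cite{TW}.

\begin{Lemma}\label{Qlem}
Let Assumption \ref{hyp} hold.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $E\in\OPS^m$ is self-adjoint, then $\nabla_\Q^j\langle Ev,v\rangle=\langle E_jv,v\rangle$ for all $j$, with $E_j\in\OPS^m$ self-adjoint.
\item Let $\varsigma(x)=\tanh x$. For $j=1,2$ one can write $\Q^j=\sum_{i=0}^j\varsigma^i\partial_x^i\mathcal R_i$ with $\mathcal R_i\in\OPS^0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For (i), note that $E_1=E\Q+\Q^*E=[E,\Q]+(\Q+\Q^*)E\in\OPS^m$, and iterate.

For (ii), let $p$ be the symbol of $\Q$. We have $\operatorname{Re}p\in S^0_{1,0}$, $p(x,-\xi)=\overline{p(x,\xi)}$ and $p(-x,-\xi)=p(x,\xi)$. Hence $p(0,\cdot)$ is real, and so it has order zero. Also $\big(p(x,\xi)-p(0,\xi)\big)/\varsigma(x)\in S^1_{1,0}$. Thus $\Q\in\varsigma\,\OPS^1+\OPS^0$. Commuting $\varsigma$ to the left gives $\Q^2\in\varsigma^2\OPS^2+\varsigma\,\OPS^1+\OPS^0$. Finally, the identity $1=(1-\partial_x^2)\D^{-2}$ shows that $\OPS^i\subset\partial_x^i\OPS^0+\OPS^0$ for $i=1,2$.
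\end{proof}

\section{Global convergence to the profile}\label{S4}

Throughout this section $\eps=0$. Let $\mathcal P$ be the set of functions
\[
\Theta(y)=\int\theta_a(y)\d\mu(a),\qquad\theta_a(y)=\frac{a^2y^2}{a^2+y^2},
\]
where $\mu$ is a probability measure on $(0,\infty)$ with $\int a\d\mu<\infty$ and $n_j:=\int a^{-j}\d\mu<\infty$ for all $j\ge1$. For such $\Theta$,
\[
M:=M[\Theta]=\int a\d\mu,\qquad q(y):=M-\frac{\H\Theta(y)}y=\int\frac{ay^2}{a^2+y^2}\d\mu .
\]
The function $q$ increases from $0$ to $M$ on $(0,\infty)$, and
\begin{equation}\label{elem}
y^2-n_2y^4\le\Theta\le\min\{y^2,\tfrac12M|y|\},\qquad q\le n_1y^2,\qquad|\Theta'|,\,|\H\Theta'|\le M .
\end{equation}
Writing $P=y^2/(a^2+y^2)$, we also obtain the one-sided bound
\begin{equation}\label{oneside}
yq'-\tfrac32q=\int\big(\tfrac12P-2P^2\big)a\d\mu\le\frac M{32}.
\end{equation}

Let $v_0$ be a Poisson mixture. Take $t_1=0$, and choose $A_1,\ell_1$ so that $\nu[\Theta]=1$ and $M[\Theta]=3$ initially. By Lemma \ref{cone}, both terms in the first equation of \eqref{mod} are positive, so the rescaling is defined on $[0,T^*)$. Moreover $\Theta(\tau)\in\mathcal P$; the negative moments are finite because $v$ is smooth. Equation \eqref{resc} becomes
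\begin{equation}\label{Peq}
\Theta_\tau+(1+q)\,y\,\Theta_y=2\Theta .
\end{equation}
By a \emph{$\mathcal P$-solution} we mean such a solution, a time translate of one, or a stationary solution of \eqref{Peq} in $\mathcal P$.

\subsection{A priori bounds}

\begin{Lemma}\label{apriori}
Every $\mathcal P$-solution exists for all $\tau\ge0$ and satisfies $2\le M\le4$ and $\sup_\tau n_j<\infty$ for all $j$. Moreover,
\begin{equation}\label{Meq}
M_\tau=M-\tfrac12M^2+\mathcal E,\qquad
\mathcal E:=\iint\frac{a^2b^2}{(a+b)^2}\d\mu(a)\d\mu(b)=\frac1\pi\Big\|\frac\Theta y\Big\|_{\dot H^{1/2}}^2 .
\end{equation}
\end{Lemma}
\begin{proof}
Divide \eqref{Peq} by $\pi y^2$ and integrate over $\R$. Since $\frac1\pi\int\Theta_y/y=M$, this gives $M_\tau=M-\frac1\pi\int q\,\Theta_y/y$. Now
\[
\frac1\pi\int_\R\frac{ay^2}{a^2+y^2}\,\frac{2b^4}{(b^2+y^2)^2}\d y=\frac{ab^3}{(a+b)^2},
\]
and the symmetric part of this kernel is $\frac12ab-\frac{a^2b^2}{(a+b)^2}$. This proves \eqref{Meq}; the second expression for $\mathcal E$ follows from Plancherel's theorem. Since $0<\mathcal E\le M^2/4$, the interval $[2,4]$ is invariant, and a stationary solution has $2<M\le4$. Lemma \ref{cont} and \eqref{elem} then show that $\tau$ ranges over $[0,\infty)$.

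Comparing the coefficients of $y^{2j+2}$ in \eqref{Peq} and using Jensen's inequality, we find, with $n_0=1$,
\[
\partial_\tau n_{2j}=-2j\,n_{2j}+\sum_{i=1}^j2(j-i+1)\,n_{2i-1}n_{2j-2i}\le-2j\,n_{2j}+j(j+1)\,n_{2j}^{1-\frac1{2j}} .
\]
Hence every $n_j$ is bounded.
\end{proof}

\subsection{The contraction}

For $\Theta\in\mathcal P$ and $\theta>0$, let $\zeta(\theta)=y^{-3/2}$, where $y>0$ solves $\Theta(y)=\theta$. Put $\zeta(\theta)=0$ if $\theta\ge\sup\Theta$. Define
\[
\mathsf d(\Theta_1,\Theta_2)^2=\int_0^\infty\big(\zeta_1(\theta)-\zeta_2(\theta)\big)^2\d\theta .
\]
This is the quadratic Wasserstein distance between the measures $\mathrm d\Theta_1$ and $\mathrm d\Theta_2$ in the coordinate $y^{-3/2}$. By \eqref{elem},
\begin{equation}\label{zeta}
|\zeta_1-\zeta_2|\le C\min\{\theta^{1/4},\theta^{-3/2}\},
\end{equation}
where $C$ depends only on upper bounds for $M$ and $n_2$.

\begin{Proposition}\label{contr}
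Any two $\mathcal P$-solutions satisfy $\mathsf d(\Theta_1(\tau),\Theta_2(\tau))\le e^{-3\tau/8}\,\mathsf d(\Theta_1(0),\Theta_2(0))$.
\end{Proposition}
\begin{proof}
Along the characteristics of \eqref{Peq}, $\dot y=(1+q)y$ and $\dot\theta=2\theta$. Thus, for fixed $\vartheta>0$, the function $\tau\mapsto\zeta_i(\tau,e^{2\tau}\vartheta)$ solves
\[
\dot\zeta=-\tfrac32\zeta+G_i(\zeta),\qquad G_i(\zeta)=-\tfrac32\,\zeta\,q_i(\zeta^{-2/3}),\quad G_i(0)=0 .
\]
By \eqref{elem}, $|G_i(\zeta_i)|$ obeys the bound in \eqref{zeta} as well. We may therefore differentiate under the integral sign:
\begin{equation}\label{dd}
\frac{\mathrm d}{\mathrm d\tau}\mathsf d^2=(2-3)\,\mathsf d^2+2\int_0^\infty(\zeta_2-\zeta_1)\big(G_2(\zeta_2)-G_1(\zeta_1)\big)\d\theta .
\end{equation}
The integrand equals
\[
\int_{\zeta_1}^{\zeta_2}\big[G_2(\zeta_2)-G_2(\zeta)\big]\d\zeta+\int_{\zeta_1}^{\zeta_2}\big[G_1(\zeta)-G_1(\zeta_1)\big]\d\zeta+\int_{\zeta_1}^{\zeta_2}(G_2-G_1)(\zeta)\d\zeta .
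\]
By \eqref{oneside}, $G_i'=yq_i'-\frac32q_i\le\frac18$. Each of the first two terms is therefore at most $\frac1{16}(\zeta_2-\zeta_1)^2$, whatever the order of $\zeta_1$ and $\zeta_2$.

For the third term, observe that $\zeta_i(\theta)>y^{-3/2}$ if and only if $\theta<\Theta_i(y)$. Let $\rho=\mu_2-\mu_1$. By Fubini's theorem,
\begin{align*}
\int_0^\infty\!\!\int_{\zeta_1}^{\zeta_2}(G_2-G_1)\d\zeta\d\theta
&=-\frac94\int_0^\infty\frac{(q_2-q_1)(\Theta_2-\Theta_1)}{y^4}\d y\\
&=-\frac94\iint\!\int_0^\infty\frac{ab^2\d y}{(a^2+y^2)(b^2+y^2)}\d\rho(a)\d\rho(b)\\
&=-\frac{9\pi}8\iint\frac b{a+b}\d\rho(a)\d\rho(b)=-\frac{9\pi}{16}\Big(\int\mathrm d\rho\Big)^2=0 .
\end{align*}
All these integrals converge absolutely, and the last step uses that $\mu_1$ and $\mu_2$ are probability measures. Hence \eqref{dd} gives $\frac{\mathrm d}{\mathrm d\tau}\mathsf d^2\le-\frac34\mathsf d^2$.
\end{proof}

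\subsection{The profile and its exponent}

\begin{Proposition}\label{prof}
There is a stationary solution $\bT\in\mathcal P$ of \eqref{Peq}, with measure $\bar\mu$, such that $\mu_\tau\to\bar\mu$ weakly for every $\mathcal P$-solution. It satisfies $2<\bar M<3$. With $\alpha=2/(1+\bar M)$, we have $\bT(y)\sim c_*|y|^\alpha$ at infinity for some $c_*>0$, and
\begin{equation}\label{decay}
\bT'(y)\approx y\langle y\rangle^{\alpha-2}\ \ (y>0),\qquad
|\partial^n\bT|+|\partial^n\H\bT|\lesssim\langle y\rangle^{\alpha-n},\qquad
|\partial^n\Lambda^r\bT|\lesssim\langle y\rangle^{\alpha-r-n}
\end{equation}
for all $n\ge0$ and $r\ge1$.
\end{Proposition}
\begin{proof}
\emph{Step 1: convergence.} Fix a $\mathcal P$-solution. By Lemma \ref{apriori}, the measures $\mu_\tau$ are tight on $(0,\infty)$, and by Fatou's lemma every weak limit point defines an element $\bT\in\mathcal P$. Proposition \ref{contr} and \eqref{zeta} give
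\[
\mathsf d(\Theta(\tau),\Theta(\tau+h))\le Ce^{-3\tau/8}\qquad\text{for all }h\ge0 .
\]
By Fatou's lemma again, $\mathsf d(\Theta(\tau),\bT)\le Ce^{-3\tau/8}$. Hence the limit point is unique and $\mu_\tau\to\bar\mu$.

For fixed $y$, the kernels of $\Theta$, $y\Theta_y$ and $q$ are bounded and continuous in $a$. Integrating \eqref{Peq} over $[\tau,\tau+1]$ and letting $\tau\to\infty$, we obtain
\begin{equation}\label{stat}
(1+\bar q)\,y\,\bT'=2\bT .
\end{equation}
Two stationary solutions coincide by Proposition \ref{contr}, so $\bT$ does not depend on the chosen solution. The proof of Lemma \ref{apriori} gives $2<\bar M\le4$.

\emph{Step 2: far field.} By \eqref{stat}, $y\bT'/\bT$ decreases to $\alpha<\frac23$. Hence $\bT\lesssim y^{2/3}$ for $y\ge1$. Since
\begin{equation}\label{tail}
\mu([a,\infty))\le2\,\Theta(a)/a^2\qquad\text{for all }\Theta\in\mathcal P,
\end{equation}
it follows that $\bar M-\bar q=\int a^3(a^2+y^2)^{-1}\d\bar\mu\lesssim y^{-1/3}$. Then \eqref{stat} shows that $\bT/y^\alpha$ has a positive finite limit. This gives the first bound in \eqref{decay}, and also $\bar\mu([a,\infty))\lesssim a^{\alpha-2}$. Consequently,
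\[
\int\frac{a^3\d\bar\mu}{(a+|y|)^{1+k}}\lesssim\langle y\rangle^{\alpha-k}\qquad(k\ge1).
\]
Since $\theta_a=a^2-a^3\operatorname{Re}(a-\mathrm iy)^{-1}$, the remaining bounds in \eqref{decay} follow.

\emph{Step 3: $\bar M<3$.} As a function of $r=y^2$, $1+\bar q$ is a complete Bernstein function. Hence $2/(1+\bar q)$ is a Stieltjes function, and it decreases from $2$ to $\alpha$. Put $\gamma=1-\frac\alpha2=\bar M/(1+\bar M)$. Then
\[
\frac2{1+\bar q}=2-2\gamma\int\frac{\beta y^2}{1+\beta y^2}\d\varpi(\beta)
\]
for a probability measure $\varpi$ on $(0,\infty)$. Integrating \eqref{stat} gives the first equality in
\[
\frac{\bT(y)}{y^2}=\exp\Big(-\gamma\int\log(1+\beta y^2)\d\varpi(\beta)\Big)=\mathbb E\,(1+Zy^2)^{-\gamma}.
\]
The second equality is the Markov--Krein identity \cite{CR}, in which $Z>0$ is the mean of a Dirichlet process with base measure $\gamma\varpi$.

Let $M_\gamma$ and $\mathcal E_\gamma$ be the values of $M$ and $\mathcal E$ for the function $y^2(1+y^2)^{-\gamma}$. Scaling and Minkowski's inequality give
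\[
\bar M=M_\gamma\,\mathbb EZ^{-1/2},\qquad\bar{\mathcal E}^{1/2}\le\mathcal E_\gamma^{1/2}\,\mathbb EZ^{-1/2},
\]
with equality only if $Z$ is constant. In that case \eqref{stat} would give $\bar q=\gamma Zy^2/(1+(1-\gamma)Zy^2)$. Then $\bar\mu$ would be a Dirac mass and $\bT$ would be bounded, which is false. So the inequality is strict.

The Fourier transform $\phi(k)$ of $(1+y^2)^{-\gamma}$ solves $k\phi''+(2-2\gamma)\phi'=k\phi$ for $k>0$. It decays exponentially, and $\phi'=O(k^{2\gamma-2})$ at $0$. Also $\phi(0)=\pi M_\gamma$ and $\int_0^\infty k\phi'^2=\pi^2\mathcal E_\gamma$. Testing the equation with $k\phi'$ and with $\phi$ gives
\[
\int_0^\infty k\phi^2=(2\gamma-1)\int_0^\infty k\phi'^2,\qquad\int_0^\infty k(\phi^2+\phi'^2)=\big(\gamma-\tfrac12\big)\phi(0)^2 .
\]
Thus $\mathcal E_\gamma/M_\gamma^2=(2\gamma-1)/(4\gamma)$. By \eqref{Meq},
\[
\frac12-\frac1{\bar M}=\frac{\bar{\mathcal E}}{\bar M^2}<\frac{2\gamma-1}{4\gamma}=\frac{\bar M-1}{4\bar M},
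\]
which is $\bar M<3$.
\end{proof}

We set $\lambda=2/(\bar M-1)\in(1,2)$, so that $\alpha=\lambda/(1+\lambda)$. Equation \eqref{stat} can be rewritten as $\big((1+\lambda)y-\frac\lambda2\H\bT\big)\bT'=\lambda\bT$. This is the equation for the self-similar solution in Theorem \ref{T1}(i).

\begin{Proposition}\label{Xconv}
We have $\bT\in X$, and $\Theta(\tau)\to\bT$ in $X$ for every $\mathcal P$-solution.
\end{Proposition}
\begin{proof}
The map $a\mapsto\theta_a\in X$ is continuous, and $\|\theta_a\|_X\approx a^{5/4}+a^{-5/2}$. This weight is $\bar\mu$-integrable because $2-\alpha>\frac54$, so $\bT\in X$. For the convergence it suffices to show that the weight is uniformly integrable with respect to $\mu_\tau$. Near $a=0$ this follows from the bound on $n_4$.

For large $a$, choose $R$ with $\bar q(R)>2$. There is $\tau_0$ such that $q(\tau,y)\ge2$ for $\tau\ge\tau_0$ and $y\ge R$. In this region $\Theta\,y^{-2/3}$ is nonincreasing along characteristics. Every characteristic enters the region either at $y=R$, where $\Theta\le R^2$, or at $\tau=\tau_0$, where $\Theta\,y^{-2/3}$ is bounded. Hence $\Theta\lesssim y^{2/3}$ there. By \eqref{tail}, $\mu_\tau([a,\infty))\lesssim a^{-4/3}$ uniformly for $\tau\ge\tau_0$, and $\frac43>\frac54$.
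\end{proof}

\section{Self-similar singularity formation under pseudo-differential noise}\label{S5}

\subsection{A dissipative quadratic form}

Put $\bar V=(1+\bar q)y=(1+\bar M)y-\H\bT$. For $f=\Theta-\bT$, equation \eqref{resc} reads
\[
f_\tau=Lf+u_ff',\qquad Lf=-\bar Vf'+2f+u_f\bT',\qquad u_f=\H f-(M[f]+\nu[f])\,y .
\]
The linearisation of the distance $\mathsf d$ suggests the form
\[
\B_0(f,f)=\nu[f]^2+\int_0^\infty(\Pi f)^2\,w\d y,\qquad w=\frac1{y^5\,\bT'},\qquad\Pi f=f-\nu[f]\bT .
\]
By \eqref{decay}, $w\approx y^{-6}\langle y\rangle^{2-\alpha}$. Hardy's inequality gives, for even $G$ with $G(0)=0$,
\begin{equation}\label{B0}
\B_0(G,G)\lesssim\|G\|_{H^3(0,1)}^2+\int_1^\infty G^2y^{-4-\alpha}\d y .
\end{equation}
In particular, $\B_0$ is bounded on $X$, and it is positive definite.

We carry out the next computation for $f$ in the span of $\bT$ and of the functions $\phi-\phi(0)$ with $\phi$ an even Schwartz function. The resulting expressions are continuous on $X$, and they define the pairings for all $f\in X$.

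\begin{Lemma}\label{lin}
For a sufficiently large constant $K_0$, the form $\B=\langle\cdot,\cdot\rangle_X+K_0\B_0$ satisfies
\[
\B(f,Lf)\le-\tfrac18\|f\|_X^2,\qquad|\B(f,u_ff')|\lesssim\|f\|_X^3 .
\]
\end{Lemma}
\begin{proof}
\emph{Step 1: the weighted form.} Since $u_{\bT}=-\bar V$, we have $L\bT=-2\bT$. Also $\nu[Lf]=-2\nu[f]$. Hence $\Pi$ commutes with $L$, and it suffices to treat the case $\nu[f]=0$.

Then $h=f/y^2$ is even, $h$ and $h/y$ belong to $L^2$, and $u_f=y^2\H h$. Since $\H h(0)=0$, we have $\H(h/y)=(\H h)/y$. As $\H$ is skew-adjoint, it follows that
\begin{equation}\label{cancel}
2\int_0^\infty f\,u_f\,\bT'\,w\d y=\int_\R\frac{h\,\H h}y\d y=0 .
\end{equation}
By \eqref{stat}, $(\bar Vw)'=(2\bar V'-5\bar V/y-2)w$. Integration by parts and \eqref{oneside} now give
\[
\int_0^\infty f\,Lf\,w\d y=\int_0^\infty\big(-\tfrac12+y\bar q'-\tfrac32\bar q\big)f^2w\d y\le-\frac38\int_0^\infty f^2w\d y .
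\]
Therefore $\B_0(f,Lf)\le-\frac38\B_0(f,f)$ for all $f$.

\emph{Step 2: the Sobolev form.} Call a quadratic form \emph{compact} if it is bounded on $X$ and tends to zero along weakly null sequences. We claim that
\begin{equation}\label{sob}
\langle f,Lf\rangle_X\le-\tfrac14\|f\|_X^2+\mathcal K(f)\qquad\text{with $\mathcal K$ compact.}
\end{equation}
Put $g=f'$ and $\bar U=\H\bT$. Then
\[
(Lf)'=-(\bar Vg)'+2g+\bT'\H g+\bT''\H f-(M[f]+\nu[f])(y\bT')' .
\]
The last term has rank one, and $y\bT'\in X$. We use \eqref{X}, \eqref{decay} and Rellich's theorem, together with $\langle y\rangle^{\alpha-1}\in L^4$ and $\langle y\rangle^{\alpha-5/4}\in L^2$ for the tails. They show that $f\mapsto\bT''\H f$ is compact into $H^4$, and that $f\mapsto\bT'\H g$ and $f\mapsto\bar U'g$ are compact into $H^3$.

The same facts show that the $\dot H^5$ part of $\langle f,Lf\rangle_X$ equals, up to a compact form,
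\[
\int\big(2-\tfrac92\bar V'\big)(g^{(4)})^2+\frac12\int g^{(4)}\,[\bT',\H]\,g^{(4)} .
\]
Here $\bar V'\ge1$. The commutator is compact on $L^2$, because $\bT'$ is a uniform limit of rational functions, for which the commutator has finite rank.

Up to a compact form, the $\dot H^{5/4}$ part equals
\[
\big(2-\tfrac34(1+\bar M)\big)\|g\|_{\dot H^{1/4}}^2+\langle\bar Ug',g\rangle_{\dot H^{1/4}} ,
\]
and the first coefficient is at most $-\frac14$. For Lipschitz $u$, the Gagliardo formula gives
\begin{equation}\label{gag}
\langle ug',g\rangle_{\dot H^{1/4}}=-c\iint\frac{(g(x)-g(y))^2}{|x-y|^{3/2}}\Big(u'(x)+u'(y)-\frac32\,\frac{u(x)-u(y)}{x-y}\Big)\d x\d y .
\end{equation}
This is $O(\|u'\|_{L^\infty}\|g\|_{\dot H^{1/4}}^2)$, and it is a compact form if $u\in C_c^\infty$. By \eqref{decay}, $\bar U$ is a limit of such functions in the Lipschitz seminorm. This proves \eqref{sob}.

\emph{Step 3: combining the two forms.} There is $C$ such that $\mathcal K(f)\le\frac18\|f\|_X^2+C\B_0(f,f)$. Otherwise we could find unit vectors $f_n$ with $\B_0(f_n,f_n)\to0$ and $\mathcal K(f_n)>\frac18$. Since $\B_0$ is positive definite, $f_n\rightharpoonup0$, which contradicts compactness. Now take $K_0=8C/3$.

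\emph{Step 4: the nonlinear term.} By \eqref{X}, $\|u_f'\|_{W^{3,\infty}}+\|u_f''\|_{H^3}\lesssim\|f\|_X$. The $\dot H^5$ part is bounded by the Leibniz rule and one integration by parts. The $\dot H^{5/4}$ part is bounded by \eqref{gag} and the algebra property of $L^\infty\cap\dot H^{1/4}$. The $\B_0$ part is bounded by \eqref{B0}, since $|u_ff'|\lesssim|y|\,\|f\|_X^2$.
\end{proof}

\subsection{Trapping near the profile}

For even $v\in H^5$ and $A,\ell>0$, define
\[
\Y(v,A,\ell)=\B(f,f)+\mathsf z^2+\ell^{1/8},\qquad f=Sv-\bT,\qquad\mathsf z=A^{-1}\ell^{3/4}\|v\|_{L^2}.
\]
If $\Y\le1$, then $\ell\le1$, and by scaling
\begin{equation}\label{scal}
\|v\|_{H^r}\lesssim A\,\ell^{1/2-r}\qquad\text{for }r\in\{\tfrac54,5\}.
\end{equation}
The next lemma says that the noise is subcritical: its effect on $\Y$ is bounded independently of the scales $A$ and $\ell$.

\begin{Lemma}\label{noise}
If $v\in H^9$ is even and $\Y\le1$, then $|\nabla_\Q\Y|+|\nabla_\Q^2\Y|\le C$, where $C$ depends only on $\Q$.
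\end{Lemma}
\begin{proof}
Up to terms that do not depend on $v$,
\[
\Y=\big(\|Sv\|_X^2+\mathsf z^2\big)-2\langle\bT,Sv\rangle_X+K_0\B_0(f,f).
\]
The bracket equals $A^{-2}\ell^{3/2}\|v\|_{L^2}^2+\sum_{r\in\{5/4,5\}}A^{-2}\ell^{2r-1}\langle\Lambda^{2r}v,v\rangle$. Each $\Lambda^{2r}$ is the sum of a self-adjoint element of $\OPS^{2r}$ and a bounded multiplier with compact support. Lemma \ref{Qlem}(i) and \eqref{scal} therefore bound the first two derivatives of the bracket along $\Q$.

For the other two terms it suffices to bound $\langle\bT,G\rangle_X$ and $\B_0(G,G)$ for $G=S\Q^jv$, $j=1,2$. By Lemma \ref{Qlem}(ii),
\[
G=\sum_{i=0}^j\varsigma_\ell^i\,\partial_y^ig_i,\qquad g_i=S\mathcal R_iv,\qquad\varsigma_\ell(y)=\ell^{-1}\tanh(\ell y).
\]
Here $|\partial^n\varsigma_\ell|\lesssim\langle y\rangle^{1-n}$ uniformly in $\ell\le1$. By \eqref{scal}, the $g_i$ are bounded in $\dot H^{5/4}\cap\dot H^5$, so they obey the bounds in \eqref{X}. Hence $\|G\|_{H^3(0,1)}\lesssim1$, and $|G|\lesssim y+y^2|g_2''|$ for $y\ge1$, where $g_2=0$ if $j=1$. Now \eqref{B0} gives $\B_0(G,G)\lesssim1$.

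Finally, let $\Phi=(\Lambda^{5/2}+\Lambda^{10})\bT$. Integration by parts and \eqref{decay} give
\[
|\langle\bT,G\rangle_X|\le\sum_i\int|g_i|\,\big|\partial_y^i(\varsigma_\ell^i\Phi)\big|\d y\lesssim\int\langle y\rangle^{\frac34+\alpha-\frac52}\d y<\infty,
\]
because $\alpha<\frac34$.
\end{proof}

\begin{Proposition}\label{trap}
There is an absolute constant $\delta_0>0$ with the following property. Let $v$ solve \eqref{sccf} with even data in $H^9$, and fix $t_1\ge0$ and $A_1,\ell_1>0$. On the event
\[
\big\{t_1<T^*,\ \Y(v(t_1),A_1,\ell_1)\le\delta_0/2\big\},
\]
the conditional probability, given $\mathcal F_{t_1}$, that \eqref{ss} holds and $T^*\le t_1+\ell_1/A_1$ is at least
\[
1-C\exp\big(-cA_1/(\eps^2\ell_1)\big).
\]
The constants depend only on $\Q$. If $\eps=0$, the conclusion always holds.
\end{Proposition}
\begin{proof}
Define $A,\ell,\tau$ by \eqref{mod}, and stop when $\Y$ reaches $\delta_0$. Before that time, $|\kappa-1-\bar M|\lesssim\Y^{1/2}$. Since $\bar M>2$, we have $\kappa\ge3$ if $\delta_0$ is small. In particular, $1/\ell$ increases, so the rescaling remains well defined.

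The functional $\Y$ is a polynomial of degree two in $v\in H^5$ and is $C^1$ in $(A,\ell)$, so It\^o's formula applies. We first compute the terms that do not come from the noise, per unit of $\tau$. The term $\B(f,f)$ contributes $2\B(f,Lf+u_ff')$; this is clear for Schwartz $v$ and extends by continuity. By Lemma \ref{lin}, it is at most $-\frac14\|f\|_X^2+C\|f\|_X^3$. The term $\ell^{1/8}$ contributes at most $-\frac38\ell^{1/8}$. The term $\mathsf z^2$ contributes
\[
\big(4-\tfrac32\kappa\big)\mathsf z^2-A^{-3}\ell^{5/2}\int v^2\Lambda v\d x\le-\tfrac12\mathsf z^2+C\ell^{1/4}.
\]
Here we used $|\int v^2\Lambda v|\le\|v\|_{L^{8/3}}^2\|\Lambda v\|_{L^4}\lesssim\|v\|_{H^{5/4}}^3$ and \eqref{scal}. Note that $\ell^{1/4}\le\Y^2$.

Decreasing $\delta_0$ and using Lemma \ref{noise}, we find $\delta\in(0,\frac14]$ such that
\[
\mathrm d\Y\le-\delta\,\Y\d\tau+C\eps^2\d t+\eps\,\Gamma\d W,\qquad|\Gamma|\le C .
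\]
Since $\mathrm dt\le(\ell_1/A_1)e^{-\tau}\d\tau$, it follows that
\[
e^{\delta\tau}\Y\le\frac{\delta_0}2+C\eps^2\frac{\ell_1}{A_1}+\mathcal M_t,\qquad\langle\mathcal M\rangle_\infty\le C\eps^2\frac{\ell_1}{A_1},
\]
where $\mathcal M$ is a stopped continuous martingale. We may assume that $C\eps^2\ell_1/A_1\le\delta_0/8$, since otherwise the asserted bound is trivial for a suitable $C$. By the exponential martingale inequality, $\sup\mathcal M\le\delta_0/4$ with the stated probability. On that event $\Y$ never reaches $\delta_0$, and $\Y\le\delta_0e^{-\delta\tau}$ on $[t_1,T^*)$.

By Lemma \ref{cont}, $T^*\le t_1+\ell_1/A_1$ and $\tau\to\infty$. Since $\kappa=1+\bar M+O(e^{-\delta\tau/2})$, the quantity $e^{(1+\bar M)\tau}\ell$ has a positive limit. Therefore
\[
T^*-t=\int_\tau^\infty\frac\ell A\d\tau'\sim\frac1{\bar M-1}\,\frac\ell A=\frac\lambda2\,\frac\ell A .
\]
It follows that $\ell\sim b(T^*-t)^{1+\lambda}$ and $A\sim\frac\lambda2b(T^*-t)^\lambda$ for some $b>0$. Dilations act continuously on $X$, so \eqref{ss} holds.
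\end{proof}

\subsection{Reaching the trapping region}

The proof of the next lemma follows the support argument of Stroock and Varadhan \cite{StV}.

\begin{Lemma}\label{reach}
Let $u\in C([0,t_1];H^9)$ solve \eqref{ccf}, and let $r>0$. Let $v$ solve \eqref{sccf} with $v_0\in H^9$, and put
\[
\Omega_r=\big\{T^*>t_1,\ \|v(t_1)-u(t_1)\|_{H^5}<r\big\}.
\]
If $\|v_0-u(0)\|_{H^5}$ is small enough, depending only on $u$ and $r$, then $\Omega_r$ holds when $\eps=0$. For every $\eps>0$ we then have $\p(\Omega_r)>0$ and $\p(\Omega_r)\ge1-Ce^{-c/\eps^2}$.
\end{Lemma}
\begin{proof}
Put $F_0=\|v-u(t)\|_{H^5}^2$. By Lemma \ref{Qlem}(i),
\[
F_j:=\nabla_\Q^jF_0=\langle E_jv,v\rangle-2\langle\D^{10}u,\Q^jv\rangle\qquad(1\le j\le4),
\]
with $E_j\in\OPS^{10}$ self-adjoint. Let $F_j'=\partial_tF_j-DF_j[(\H v)\partial_xv]$. We claim that, while $F_0\le1$,
\[
|F_j|\le C\ \ (j\le4),\qquad|F_0'|\le CF_0,\qquad|F_1'|+|F_2'|\le C .
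\]
The first bound uses $u\in H^9$, and the second is the usual energy estimate. For the third, the only delicate term is $\langle E_j((\H v)\partial_xv),v\rangle$. Write $E_j=\D^5\mathcal R\D^5$ with $\mathcal R\in\OPS^0$ self-adjoint, and put $a=\H v$ and $z=\D^5v$. By the Kato--Ponce estimate, this term differs by $O(\|v\|_{H^5}^3)$ from
\[
\langle\mathcal Ra\,\partial_xz,z\rangle=\tfrac12\big\langle\big([\mathcal R,a]\partial_x+a[\mathcal R,\partial_x]-a'\mathcal R\big)z,z\big\rangle .
\]
The operator on the right is bounded on $L^2$ by $C\|a\|_{W^{1,\infty}}$, by the Coifman--Meyer commutator estimate \cite[\S3.6]{Tay}. This proves the claim.

Let $B=\eps W$ and $F=F_0-BF_1+\frac12B^2F_2$. It\^o's formula gives
\[
\mathrm dF=\Big(F_0'-BF_1'+\tfrac12B^2F_2'+\tfrac{\eps^2}2BF_3+\tfrac{\eps^2}4B^2F_4\Big)\d t+\tfrac12B^2F_3\d B .
\]
Fix $\eta\in(0,1)$, and stop at $t_1$, or when $F_0=1$, or when $|B|=\eta$. By \eqref{crit}, the solution exists up to this time. We obtain
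\[
F_0(t)\le F_0(0)+C(1+\eps^2)\eta+C\int_0^tF_0\d t'+\mathcal M_t,\qquad\langle\mathcal M\rangle_\infty\le C\eps^2\eta^4 .
\]
If $F_0(0)$ and $(1+\eps^2)\eta$ are small, Gronwall's inequality shows that
\[
\Omega_r\supset\Big\{\sup_{[0,t_1]}|B|<\eta\Big\}\setminus\big\{\sup\mathcal M>\sqrt\eta\big\}.
\]
The removed event has probability at most $\exp(-c\,\eps^{-2}\eta^{-3})$. The first event has probability at least $c\exp(-C\eps^2\eta^{-2})$, and also at least $1-2\exp(-c\,\eta^2\eps^{-2})$. For fixed $\eps$, a small $\eta$ therefore gives $\p(\Omega_r)>0$. For $\eps\le1$, a fixed small $\eta$ gives the exponential bound, and for $\eps>1$ that bound is trivial after increasing $C$. The case $\eps=0$ is Gronwall's inequality alone.
\end{proof}

\subsection{Conclusion of the proofs of Theorems \ref{T1} and \ref{T2}}

Part (i) of Theorem \ref{T1} was proved in Section \ref{S4}.

For part (ii), let $v_0$ be a Poisson mixture, rescaled as in Section \ref{S4}. Since $(\H v)\partial_xv\ge0$, we have $0\le v\le v_0$, so $\|v\|_{L^2}$ is bounded. Since $\kappa\ge3$, both $\ell$ and $A^{-1}\ell^{3/4}$ tend to zero. Together with Proposition \ref{Xconv}, this gives $\Y\to0$. Proposition \ref{trap} with $\eps=0$ then yields \eqref{ss}.

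Now let $u$ be the solution of \eqref{ccf} with datum in $\mathcal U$, and let $T$ be its lifespan. Put $\ell=b(T-t)^{1+\lambda}$ and $A=\frac\lambda2b(T-t)^\lambda$. By \eqref{ss}, $\|\Lambda u\|_{L^4}\lesssim(T-t)^{-(3-\lambda)/4}$, which is integrable in time. Moreover,
\[
\frac{\mathrm d}{\mathrm dt}\|u\|_{L^2}^2\le\|\Lambda u\|_{L^4}\,\|u\|_{L^2}^{3/2}\,\|u\|_{L^\infty}^{1/2},
\]
and $\|u\|_{L^\infty}$ is conserved. Hence $\|u\|_{L^2}$ is bounded. It follows that
\[
\Y(u(t),A(t),\ell(t))\to0\quad\text{and}\quad A(t)/\ell(t)\to\infty\qquad\text{as }t\uparrow T .
\]
Choose $t_1<T$ at which $\Y<\delta_0/4$, and let $A_1,\ell_1$ be the corresponding scales. By continuity there is $r>0$ such that $\Y(v,A_1,\ell_1)\le\delta_0/2$ for all even $v$ with $\|v-u(t_1)\|_{H^5}<r$.

Lemma \ref{reach} and Proposition \ref{trap} with $\eps=0$ now show that $\mathcal U$ is open. This completes the proof of Theorem \ref{T1}.

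For $\eps>0$, the same two results give
\[
\p\big(\Omega_*\cap\{T^*\le t_1+\ell_1/A_1\}\big)\ge\p(\Omega_r)\Big(1-Ce^{-cA_1/(\eps^2\ell_1)}\Big).
\]
With $t_1$ fixed, this is the exponential bound of Theorem \ref{T2}. For a given $\eps$, the right-hand side is positive if $t_1$ is chosen close enough to $T$. Finally, suppose that $v$ solves \eqref{sccf} with $\eps=1$ and datum $Nv_0$. Then $N^{-1}v(t/N)$ solves \eqref{sccf} with $\eps=N^{-1/2}$, datum $v_0$ and the Brownian motion $N^{1/2}W(t/N)$. This gives the last assertion of Theorem \ref{T2}.\qed

\subsection{Blow-up rate and cusp: proof of Theorem \ref{T3}}

Put $\ell=b(T^*-t)^{1+\lambda}$ and $A=\frac\lambda2b(T^*-t)^\lambda$, so that $A=\frac\lambda2b^{1-\alpha}\ell^\alpha$. By \eqref{ss} and \eqref{X},
\[
(T^*-t)\,\Lambda v(t,\ell y)\longrightarrow\tfrac\lambda2\,\H\bT'(y)\qquad\text{uniformly in }y .
\]
By \eqref{elem}, $|\H\bT'|\le\bar M=\H\bT'(0)$. Since $\frac\lambda2\bar M=1+\frac\lambda2$, this proves \eqref{rate}.

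For the cusp we use the Doss--Sussmann transformation. Let $\psi_s$ be the flow of the vector field $\eps\sigma$; it is the identity if $\eps=0$. The function $\tilde v(t)=v(t)\circ\psi_{-W(t)}$ solves, pathwise,
\[
\partial_t\tilde v+\tilde u\,\partial_x\tilde v=0,\qquad\tilde u=\big(\psi_{W(t)}'\,\H v\big)\circ\psi_{-W(t)} .
\]
The maps $\psi_s$ are odd, and $\psi_s'-1$ is a Schwartz function, locally uniformly in $s$. Fix a path for which \eqref{ss} holds. By \eqref{X},
\[
[\tilde u]_{C^{3/4}}+[\tilde v]_{C^{3/4}}\le CA\ell^{-3/4},\qquad\tilde u(t,0)=0 .
\]
Since $\int_{t_0}^{T^*}A\ell^{-3/4}\d t\le C\ell(t_0)^{1/4}$, the distance $d(t)$ between any two characteristics satisfies
\begin{equation}\label{sep}
\big|d(t)^{1/4}-d(t_0)^{1/4}\big|\le C_1\,\ell(t_0)^{1/4}\qquad(0\le t_0\le t<T^*).
\end{equation}

Fix $R>(2C_1)^4$, and consider two points at time $t$ whose distance $d(t)$ is small. If $d(t)\le R\ell(t)$, the two values of $\tilde v$ differ by at most $CA(d/\ell)^{3/4}\le C_R\,d(t)^\alpha$. Otherwise, follow the two characteristics backwards. By \eqref{sep}, $d(0)<R\ell(0)$, so there is $t_0<t$ with $d(t_0)=R\ell(t_0)$. Using \eqref{sep} again,
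\begin{equation}\label{freeze}
d(t)=R\,\ell(t_0)\big(1+O(R^{-1/4})\big).
\end{equation}
The difference of the two values is conserved along the characteristics, so it is at most $C_RA(t_0)\le C_R\,d(t)^\alpha$. Since $\tilde v$ is bounded, it is therefore bounded in $C^\alpha$. The velocity is locally bounded by an integrable function of time, so $\tilde v(t)$ converges locally uniformly as $t\uparrow T^*$. Both facts carry over to $v$.

Finally, apply \eqref{freeze} to the points $0$ and $x>0$, let $t\uparrow T^*$, and then let $x\downarrow0$. The times $t_0$ tend to $T^*$. With $k=\psi'_{-W(T^*)}(0)$, \eqref{ss} gives
\[
\tilde v(t_0,0)-\tilde v(t_0,R\ell(t_0))=A(t_0)\big(\bT(kR)+o(1)\big).
\]
Hence every limit point of $x^{-\alpha}\big(\tilde v(T^*,0)-\tilde v(T^*,x)\big)$ as $x\downarrow0$ has the form
\[
\tfrac\lambda2\,b^{1-\alpha}R^{-\alpha}\,\bT(kR)\big(1+O(R^{-1/4})\big).
\]
Letting $R\to\infty$ shows that the limit exists and equals $\frac\lambda2b^{1-\alpha}c_*k^\alpha$. Undoing the change of variables removes the factor $k^\alpha$.\qed

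\end{document}
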